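# Mixing of Open ASEP in the Weakly Asymmetric Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the total variation mixing of open ASEP on $N$ sites with asymmetry $\lambda=O(N^{-1/2})$, in the maximal current phase and around the triple point. When $\lambda$ is of order $N^{-1/2}$ we prove that the mixing time is of order $N^2$, as conjectured by Ferrari and Schmid, and that there is no cutoff. Under the scaling of Corwin and Shen we show that the distance to stationarity converges to that of the open KPZ equation. When $\lambda\sqrt N\to0$ we prove cutoff with a Gaussian profile. Thus cutoff is lost exactly at the KPZ scale.

## 1 Introduction

The open asymmetric simple exclusion process (ASEP) describes particles driven through a channel between two reservoirs. Its steady state carries a current. The dynamics are therefore not reversible, and many of the usual tools for measuring the speed of convergence are unavailable.

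Corwin and Shen [CS] showed that with asymmetry $N^{-1/2}$, and reservoirs tuned near the triple point, the height function converges on the time scale $N^2$ to the open KPZ equation. This suggests that the process mixes in time $N^2$. A scaling limit, however, does not control total variation distance, which depends on every occupation variable. Ferrari and Schmid [FS] proved that in this regime

$$N^2/\log N\ \lesssim\ t_{\rm mix}\ \lesssim\ N^2\log^3N,$$

and conjectured that the correct order is $N^2$.

In this paper we prove that conjecture and describe the transition to which it belongs. Write $\lambda$ for the asymmetry and $\varepsilon=\lambda\sqrt N$.

- If $\varepsilon\asymp1$, the mixing time is of order $N^2$ and there is no cutoff (Theorem 2.8). This holds throughout the maximal current phase and does not require Liggett's condition on the boundary rates.
- In the scaling of [CS], the worst-case distance to stationarity at time $TN^2$ converges to that of the open KPZ equation at time $T$ (Theorem 2.9).
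- If $\varepsilon\to0$, there is cutoff at a time of order $N^2\log\min(\sqrt N,1/\varepsilon)$, with window $N^2$ and a Gaussian profile (Theorem 2.10).

We start from the idea on which [CS] is built. The Gärtner transform [G, BG] turns open ASEP into a discrete stochastic heat equation (SHE) with Robin boundary conditions; see also [GLM]. We use this equation to couple two copies of the process. Pairing it with the Robin ground state gives an exact martingale that is strictly increasing in the height function. For two ordered height functions, the difference of these martingales vanishes only when the two agree at every site. We show that if this difference starts small, it quickly reaches zero (Proposition 5.1). This converts weak convergence into convergence of total variation distances.

Forcing coalescence through the fluctuations of an area is a known strategy. It was developed by Lacoin [L], building on Wilson [W], and Labbé and Lacoin [LL] applied it with the Hopf–Cole transform on the closed segment. Those models are reversible, and in [LL] this part of the argument concerns asymmetry $o(\log N/N)$. Here the noise in the SHE may be of order one, the ground state may degenerate at the boundary, and no logarithm may be lost.

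### 1.1 Existing open ASEP mixing results

Gantert, Nestoridi and Schmid [GNS] proved that for fixed asymmetry the mixing time is of order $N$ in the high and low density phases. They conjectured order $N^{3/2}$ in the maximal current phase, which was proved for the totally asymmetric process in [Sc, SS]. Near the triple point, with asymmetry $N^{-a}$ and $a<1/2$, Ferrari and Schmid [FS] obtained order $N^{3/2+a}$. The bounds displayed above are their Theorem 1.2. The relation between mixing and the open KPZ limit is also discussed in [C].

For the symmetric process with reservoirs, cutoff is proved in [Sa] for equal densities and in [T] for unequal ones. For Gaussian profiles see [GJMM, Ch].

### 1.2 Existing closed segment and open KPZ results

On the closed segment, the order of the mixing time under weak asymmetry was found in [LP]. Cutoff was proved in [LL] outside a crossover regime. Stationary measures of the open KPZ equation were constructed in [CK], and its strong Feller property and ergodicity were proved in [KM, P2]. Proposition 5.1 is a lattice counterpart of the strong Feller property. We do not use these continuum ergodicity results.

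### Outline

Section 2 defines the model and states the theorems. Section 3 derives the microscopic SHE. Section 4 proves heat kernel, moment and positivity estimates that are uniform in the initial configuration. Section 5 contains the key coalescence estimate and the proofs of the theorems.

## 2 The model and the main results

**Definition 2.1 (Open ASEP).** Let $\lambda>0$, $p=\frac12e^{\lambda}$ and $q=\frac12e^{-\lambda}$. A configuration is $\eta\in\{\pm1\}^{\{1,\dots,N\}}$, where $+1$ denotes a particle. Subject to exclusion, particles jump right at rate $p$ and left at rate $q$. They enter and leave at site $1$ at rates $\alpha$ and $\gamma$, and at site $N$ at rates $\delta$ and $\beta$.

Let $Q_t(\eta)$ be the law at time $t$ started from $\eta$, and let $Q_\infty$ be the stationary law. Set

$$d_N(t)=\max_\eta\|Q_t(\eta)-Q_\infty\|_{\rm TV},\qquad t_{\rm mix}(\theta)=\inf\{t:d_N(t)\le\theta\}.$$

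There is *cutoff* if $t_{\rm mix}(\theta)/t_{\rm mix}(\theta')\to1$ for all $\theta,\theta'\in(0,1)$. The full and empty configurations are denoted $\oplus$ and $\ominus$.

**Definition 2.2 (Height functions).** Let $\Lambda=\{0,\dots,N\}$ and $\nabla f(x)=f(x+1)-f(x)$. A height function is a map $h:\Lambda\to\mathbb Z$ with $h(x)\equiv x \pmod 2$ and $|\nabla h|=1$. It encodes the configuration $\eta(x)=h(x)-h(x-1)$.

A site is a *peak* if all its neighbours in $\Lambda$ are lower, and a *valley* if all are higher. Peaks drop by $2$ at rate $p$ in the bulk, $\alpha$ at $0$ and $\beta$ at $N$. Valleys rise by $2$ at rates $q$, $\gamma$ and $\delta$ respectively.

Every $1$-Lipschitz function $f:\Lambda\to\mathbb R$ admits a height function with

$$f-2<h\le f. \tag{2.1}$$

Indeed, one rounds $f(x)$ down to an integer with the parity of $x$.

**Definition 2.3 (Boundary parameters).** Write

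$$\alpha=p\kappa_A\rho_A,\quad \gamma=q\kappa_A(1-\rho_A),\quad \beta=p\kappa_B(1-\rho_B),\quad\delta=q\kappa_B\rho_B .$$

With $\nu=\cosh\lambda-1$, put

$$A_N=N\big[(2\rho_A-1)\sinh\lambda+\nu(1-2/\kappa_A)\big],\qquad B_N=N\big[(1-2\rho_B)\sinh\lambda+\nu(1-2/\kappa_B)\big].$$

All parameters may depend on $N$. The following is in force throughout.

**Assumption 2.4.** For some constant $K$,

$$\varepsilon:=\lambda\sqrt N\le K,\qquad \alpha,\beta,\gamma,\delta\in[1/K,K],\qquad A_N,B_N\ge-K .$$

**Remark 2.5.** Liggett's condition is $\kappa_A=\kappa_B=1$. Under it, $\rho_A$ and $\rho_B$ are the effective reservoir densities; in general they differ from these by $O(\lambda)$. Since $A_N=(2\rho_A-1)\lambda N+O(1)$, the last assumption says that $\rho_A\ge\frac12-O(\frac1{\lambda N})$ and $\rho_B\le\frac12+O(\frac1{\lambda N})$. This covers the maximal current phase and a window around the triple point. It is automatic when $\lambda=O(1/N)$. After a bounded change of the time unit, the setting of [FS, Theorem 1.2] is a special case.

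**Definition 2.6 (Robin Laplacian).** Let $Hf(x)=\frac12\Delta f(x)=\frac12[f(x+1)-2f(x)+f(x-1)]$ for $0<x<N$, and

$$Hf(0)=\tfrac{\kappa_A}2\big[f(1)-(1+\tfrac{A_N}N)f(0)\big],\qquad Hf(N)=\tfrac{\kappa_B}2\big[f(N-1)-(1+\tfrac{B_N}N)f(N)\big].$$

This operator is self-adjoint for $\langle f,g\rangle=\frac1N\sum_xw(x)f(x)g(x)$, where $w(0)=1/\kappa_A$, $w(N)=1/\kappa_B$, and $w=1$ elsewhere. Let $E_0<\dots<E_N$ be the eigenvalues of $-H$. Let $\psi_k$ be orthonormal eigenfunctions with $\psi:=\psi_0>0$, and set $g_k=E_k-E_0$.

**Definition 2.7 (Open KPZ equation).** For $A,B\in\mathbb R$, let $\mathscr P_T$ be the heat kernel of $\frac12\partial_X^2$ on $[0,1]$ with boundary conditions $f'(0)=Af(0)$ and $f'(1)=-Bf(1)$. For a nonzero finite measure $\zeta$ on $[0,1]$ and a space-time white noise $W$, let $\mathscr Z^\zeta$ solve

$$\mathscr Z_T(X)=\int\mathscr P_T(X,X')\,\zeta(dX')+\int_0^T\!\!\int_0^1\mathscr P_{T-S}(X,X')\,\mathscr Z_S(X')\,W(dS\,dX').$$

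On bounded time intervals $\sup_{X'}\|\mathscr P_T(\cdot,X')\|_{L^2}^2\le CT^{-1/2}$. Picard iteration therefore gives a unique adapted solution with $\mathbf E\|\mathscr Z_T\|_{L^2}^2\le CT^{-1/2}$.

The function $\log\mathscr Z_T$ is the Hopf–Cole solution of the open KPZ equation. Up to an additive constant it is described by the *shape* $\mathscr Z_T/\int\mathscr Z_T$, whose law we call $\mathsf Q_T(\zeta)$. Let $\mathsf Q_\infty=\lim_{T\to\infty}\mathsf Q_T(\zeta)$ be the stationary law. Positivity of $\mathscr Z_T$ and existence of this limit are known [P2], and also follow from Section 5.3.

We can now state the main results.

**Theorem 2.8.** Suppose that $\varepsilon\ge1/K$. There are constants $c,C>0$ such that, for all large $N$ and all $T\ge0$,

$$c\,e^{-CT}\le d_N(TN^2)\le C\,e^{-cT}.$$

Moreover $\lim_{T\to0}\liminf_{N}d_N(TN^2)=1$. In particular $t_{\rm mix}(\theta)\asymp N^2$ for every $\theta\in(0,1)$, and there is no cutoff.

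**Theorem 2.9.** Take the parameters of [CS, P1]: $\lambda=N^{-1/2}$, $\kappa_A=\kappa_B=1$, $A_N=A$ and $B_N=B$, with $A,B\in\mathbb R$. Then for every $T>0$,

$$\lim_{N\to\infty}d_N(TN^2)=\mathsf d(T):=\sup_\zeta\|\mathsf Q_T(\zeta)-\mathsf Q_\infty\|_{\rm TV}.$$

**Theorem 2.10.** Suppose that $\varepsilon\to0$. Then $g_1\asymp N^{-2}$, and there are times

$$t_N=\frac1{g_1}\log\min\Big(\sqrt N,\frac1\varepsilon\Big)+O(N^2)$$

such that $d_N(t_N+s/g_1)\to\operatorname{erf}(e^{-s})$ for every $s\in\mathbb R$.

**Remark 2.11.** Under Assumption 2.4, cutoff therefore holds if and only if $\lambda\sqrt N\to0$.

Lemma 4.3 makes the cutoff time explicit. Let $\lambda=N^{-a}$ with $\frac12<a<1$. If $\rho_A=\rho_B=\frac12$, the limiting boundary conditions are Neumann and $t_{\rm mix}\sim\frac{2a-1}{\pi^2}N^2\log N$. For fixed $\rho_A>\frac12>\rho_B$ they are Dirichlet, and the constant is three times smaller.

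We do not treat $\varepsilon\to\infty$, or the high and low density phases outside the window of Remark 2.5. Theorem 2.9 is restricted to the parameters of the convergence theorem that it uses.

## 3 The Gärtner transform and its ground state

From now on $N$ is large. Constants $c,C>0$ depend only on $K$ and on parameters that have been explicitly fixed. We write $\|\cdot\|_n$ for the $L^n$ norm of a random variable.

Under Liggett's condition the next lemma is [CS, Lemma 3.1]. Dropping that condition only changes the weights of the two end sites.

**Lemma 3.1.** Let $Z_t(x)=e^{\lambda h_t(x)+\nu t}$. Then $Z_t(x)-\int_0^tHZ_s(x)\,ds$ is a martingale for each $x\in\Lambda$.

*Proof.* We have $p(e^{-2\lambda}-1)=-\sinh\lambda$ and $q(e^{2\lambda}-1)=\sinh\lambda$. So in the bulk the drift of $Z(x)$, divided by $Z(x)$, is $\nu-\sinh\lambda$ at a peak, $\nu+\sinh\lambda$ at a valley, and $\nu$ otherwise. In each case it equals $\frac12\Delta Z(x)/Z(x)$.

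At $0$ the drift is

$$\big[\nu+\kappa_A(\mathbf 1_{\eta(1)=1}-\rho_A)\sinh\lambda\big]Z(0).$$

Since $Z(1)=(\cosh\lambda+\eta(1)\sinh\lambda)Z(0)$, this is $HZ(0)$. The site $N$ is symmetric. ∎

**Definition 3.2 (Ground state transform).** The operator $\mathcal L=\psi^{-1}(H+E_0)\psi$ generates a birth and death chain $X_t$ on $\Lambda$. It is reversible for the probability measure $\pi=w\psi^2/N$. Its eigenfunctions $\varphi_k=\psi_k/\psi$ are orthonormal in $L^2(\pi)$ and have eigenvalues $-g_k$. Write $P_t(x,y)$ for its kernel and

$$G_t(x,y)=\frac{P_t(x,y)}{\pi(y)}=\sum_ke^{-g_kt}\varphi_k(x)\varphi_k(y).$$

For a constant $c_*>0$ put

$$Y_t=c_*e^{E_0t}Z_t/\psi,\qquad m_t=\pi(Y_t),\qquad \xi_t=Y_t-P_tY_0 .$$

Unless stated otherwise, $c_*$ is chosen so that $m_0=1$. The function $Y_t/m_t$ depends only on $\eta_t$, and we denote it $\bar Y[\eta_t]$.

By Lemma 3.1,

$$dY_t=\mathcal LY_t\,dt+dM_t,\qquad \xi_t=\int_0^tP_{t-s}\,dM_s . \tag{3.1}$$

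In particular the *mass* $m_t$ is a martingale. The martingales $M(x)$ are purely discontinuous and have no common jumps. Their jumps equal $(e^{\pm2\lambda}-1)Y_{t-}(x)$ and occur at a bounded rate. For $0<x<N$,

$$\frac{d}{dt}\langle M(x)\rangle_t=(1+O(\lambda))\,\lambda^2\,\big(1-\eta_t(x)\eta_t(x+1)\big)\,Y_t(x)^2. \tag{3.2}$$

We use two standard couplings.

- In the *basic coupling*, all copies use the same clocks. It preserves the sitewise order of configurations, and the number of sites where two copies disagree never increases.
- In the *height coupling* of $h^-\le h^+$, the copies share the clocks at $x$ when $h^-(x)=h^+(x)$ and use independent clocks otherwise. It preserves the order of heights. Indeed, unequal heights differ by at least $2$. Where the heights are equal, a peak of $h^+$ is a peak of $h^-$, and a valley of $h^-$ is a valley of $h^+$.

## 4 A priori estimates

### 4.1 Estimates of the transformed Robin heat kernel

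The parameters $A_N,B_N$ may tend to infinity, in which case $\psi$ degenerates at the ends. The bounds below are uniform in this respect. Let $b(x)$ be the drift of $X$, that is, its rate to the right minus its rate to the left.

**Lemma 4.1.** We have $ck^2-C\le N^2E_k\le C(k+1)^2$, and

$$c\,\frac{1+\min(x,N-x)}N\le\psi(x)\le C,\qquad|\nabla\psi|\le\frac CN. \tag{4.1}$$

The function $\sigma=\lambda^{-1}\nabla\log\psi$ is monotone and $|\sigma|\le1-c$. The jump rates of $X$ lie in $[c,C]$, and

$$b(y)-b(x)\le\frac CN\quad(x<y),\qquad -\frac C{1+N-x}\le b(x)\le\frac C{1+x}. \tag{4.2}$$

*Proof.* Let $|f|^2=\langle f,f\rangle$ and $\mathcal E(f)=N\sum(\nabla f)^2$. Summing $\nabla(f^2)$ from a point where $f^2$ is smallest gives

$$\max f^2\le C|f|\,\big(|f|+\mathcal E(f)^{1/2}\big). \tag{4.3}$$

Consequently

$$-2N^2\langle f,Hf\rangle=\mathcal E(f)+A_Nf(0)^2+B_Nf(N)^2\ \ge\ \tfrac12\mathcal E(f)-C|f|^2. \tag{4.4}$$

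The eigenvalue bounds follow by min–max comparison with the Neumann and Dirichlet Laplacians, using $\|H\|\le C$ for the top two eigenvalues.

By (4.3) and (4.4), $\psi\le C$. Hence $|\Delta\psi|\le CN^{-2}$ in the bulk, and so $|\nabla\psi|\le C/N$. Since $|\psi|=1$, we have $\psi(x_1)\ge\frac12$ at some $x_1$ whose distance from both ends is at least $cN$. As $\Delta\psi\le CN^{-2}\psi$, the maximum principle gives $\psi(x)\ge c\sinh(Cx/N)$ on $[0,x_1]$. The same argument applies on $[x_1,N]$.

The ratio of $\mathbf EZ_t=e^{tH}Z_0$ at neighbouring sites lies in $[e^{-\lambda},e^\lambda]$. Letting $t\to\infty$ shows that $|\sigma|\le1$. This gives (4.1) at the two end sites, and the bounds on the jump rates.

The ratio $r=e^{\lambda\sigma}$ satisfies

$$r(x)=2-2E_0-\frac1{r(x-1)},\qquad\text{so}\qquad r(x)-r(x-1)=-2E_0-\frac{(r(x-1)-1)^2}{r(x-1)}. \tag{4.5}$$

Thus $r$ is an orbit of an increasing map, and is monotone. Summing (4.5) gives $|E_0|\le C(\lambda/N+\lambda^2)=o(\lambda)$. The eigenvalue equations at the two ends then give $\sigma(0)=2\rho_A-1+o(1)$ and $\sigma(N-1)=2\rho_B-1+o(1)$. By monotonicity, $|\sigma|\le1-c$.

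In the bulk $b=r-1+E_0=O(\lambda)$, and there $\nabla b\le CN^{-2}$ by (4.5). Also $b(0)\ge c$ and $b(N)\le-c$. This proves the first part of (4.2). The second follows from it and from $|b(x)|\le C/(1+\min(x,N-x))$, which is a consequence of (4.1). ∎

**Proposition 4.2.** We have $g_1\ge cN^{-2}$. For fixed $T$ and $0<t\le TN^2$:

- **(a)** $\sum_y|P_t(x,y)-P_t(x',y)|\le C|x-x'|\,t^{-1/2}$.
- **(b)** $\mathbf E_x(X_t-x)^2\le Ct$.
- **(c)** $G_t(x,y)\le C(N^2/t)^{3/2}$.
- **(d)** $\sum_yP_t(x,y)^2\le C(1+t)^{-1/2}$.
- **(e)** $\sum_y(P_t(x,y)-P_t(x',y))^2\le C(1+t)^{-1/2}\min(1,|x-x'|^2/t)$.
- **(f)** If $R\ge C$, $\min(z,N-z)\ge R$ and $|x-z|\le3R$, then $\mathbf P_x(|X_{R^2}-z|\le R)\ge c$.

*Proof.* (a) Run two copies of $X$ independently until they meet. Their distance jumps by $\pm1$ at a rate in $[c,C]$. By (4.2), each jump is upward with probability at most $\frac12+C/N$. The jump chain is therefore dominated by a random walk with bias $C/N$.

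Started at $1$, this walk stays positive for $n\le CN^2$ steps with probability at most $Cn^{-1/2}$. This proves (a) for neighbours, and hence in general. Started anywhere in $[1,N]$, the walk hits zero within $cN^2$ steps with probability bounded below. So $P_{N^2}$ contracts oscillations by a factor $1-c$, and $g_1\ge cN^{-2}$.

(b) By (4.2), $(y-x)b(y)\le C$. Hence $\mathcal L(\cdot-x)^2\le C$.

(c) The function $\Gamma(t)=\max G_t$ is bounded and nonincreasing, so we may take $t\le N^2$. By (a), $G_t(\cdot,y)=P_{t/2}G_{t/2}(\cdot,y)$ has Lipschitz constant at most $C\Gamma(t/2)/\sqrt t$. For a maximizing pair $(x,y)$, it exceeds $\Gamma(t)/2$ within distance $\varrho=c\sqrt t\,\Gamma(t)/\Gamma(t/2)$ of $x$.

By (4.1), this set has $\pi$-measure at least $c(\varrho/N)^3$. Since $\pi(G_t(\cdot,y))=1$, the function $u(t)=(t/N^2)^{3/2}\Gamma(t)$ satisfies $u(t)^4\le Cu(t/2)^3$. Taking suprema gives $u\le C$.

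(d) Let $V=\psi(x)^2G_t(x,x)$ and $f=\sum_ke^{-g_kt}\psi_k(x)\psi_k$. Then $f(x)=V$ and $|f|^2\le V$. By (4.4), $\mathcal E(f)\le CVN^2/t$. So (4.3) gives $V\le CN/\sqrt t$.

Combining this with (c) and $G_t(x,y)^2\le G_t(x,x)G_t(y,y)$, we get

$$P_t(x,y)\le\frac C{\sqrt t}\,\frac{\psi(y)}{\psi(x)+\sqrt t/N}.$$

Multiply by $P_t(x,y)$ and sum over $y$. By (4.1) and (b), $\mathbf E_x\psi(X_t)\le\psi(x)+C\sqrt t/N$. This gives (d) for $t\ge1$, and the case $t\le1$ is trivial.

(e) Apply (a) on $[0,t/2]$, and then (d) and Minkowski's inequality on $[t/2,t]$.

(f) By (4.2), $b\le C/R$ to the right of $z$ and $b\ge-C/R$ to its left. The jump chain of $|X-z|$ is therefore dominated by a reflected walk with bias $C/R$. With probability bounded below, that walk stays below $R$ during all steps between $cR^2$ and $CR^2$. The number of jumps made by time $R^2$ lies in this range with probability tending to one as $R\to\infty$. ∎

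The first nontrivial eigenfunction of a birth and death chain is monotone. We take $\varphi_1$ increasing and set

$$F(\eta)=\pi(\varphi_1\bar Y[\eta]).$$

**Lemma 4.3.**

**(i)** For $k\ge1$ we have $g_k\asymp k^2/N^2$ and $|\varphi_k(x)|\le Ck^{3/2}$. Also $|\nabla\varphi_1|\le C/N$.

**(ii)** For $k\ge1$ and all $\eta$, $|\pi(\varphi_k\bar Y[\eta])|\le Ck^{3/2}(1\wedge\lambda N)$. The function $F$ is increasing for the sitewise order, and $F(\oplus)-F(\ominus)\ge c(1\wedge\lambda N)$.

**(iii)** Suppose that $A_N\to A$ and $B_N\to B$ in $(-\infty,\infty]$. Let $e_0<e_1<\cdots$ and $\Psi_k$ be the eigenvalues and normalized eigenfunctions of $-\frac12\partial_X^2$ with Robin parameters $A,B$, where $\infty$ means Dirichlet. Then $N^2E_k\to e_k$ and, with suitable signs, $\psi_k(\lfloor NX\rfloor)\to\Psi_k(X)$ uniformly.

*Proof.* (i) The bounds on $g_k$ follow from Lemma 4.1 and $g_1\ge cN^{-2}$. Next use $e^{-g_kt}\varphi_k(x)^2\le G_t(x,x)$ with $t=N^2/k^2$. For the gradient, apply (a) to $\varphi_1=e^{g_1N^2}P_{N^2}\varphi_1$.

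(ii) The first bound follows from (i) and $\pi|\bar Y-1|\le\min(2,e^{2\lambda N}-1)$. If $\eta\le\eta'$, then $\bar Y[\eta']/\bar Y[\eta]$ is nondecreasing in $x$, so $F(\eta)\le F(\eta')$.

Let $\mu_v$ be the probability measure proportional to $w\psi e^{vx}$. Then

$$F(\oplus)-F(\ominus)=\int_{-\lambda}^\lambda\operatorname{Cov}_{\mu_v}(x,\varphi_1)\,dv,$$

and the integrand is nonnegative. For $|v|\le1/N$ we have $\mu_v\ge c\pi$. Since $|\nabla\varphi_1|\le C/N$, the integrand is then at least

$$c\sum_{x,y}\pi(x)\pi(y)\,|x-y|\,|\varphi_1(x)-\varphi_1(y)|\ \ge\ cN\operatorname{Var}_\pi(\varphi_1)=cN.$$

(iii) For fixed $k$, both $\psi_k$ and $N^2\Delta\psi_k$ are bounded, by (4.3) and (4.4). So subsequential limits exist in $C^1$. They are orthonormal eigenfunctions of the limiting problem, because $N\nabla\psi_k(0)=(A_N+o(1))\psi_k(0)$, and similarly at $N$. By Sturm's oscillation theorem $\psi_k$ changes sign $k$ times, so its limit changes sign at most $k$ times. By induction the limit is $\pm\Psi_k$. ∎

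### 4.2 Moments and positivity

The following is a version of [DT, Lemma 3.1], which is also used in [CS].

**Lemma 4.4.** For $n\ge2$, $t\ge0$ and any signed measure $v$ on $\Lambda$,

$$\|v(\xi_t)\|_n^2\le C\lambda^2\sum_{j\in\mathbb Z\cap[0,t)}\ \sum_y(vP_{t-j})(y)^2\,\|Y_j(y)\|_n^2 .$$

*Proof.* Put $f_s=vP_{t-s}$. The number of jumps at $y$ during $(j,j+1]$ is dominated by a Poisson variable $J$ of bounded mean, independent of the past. On this interval $Y_s(y)\le Ce^{2\lambda J}Y_j(y)$. The Burkholder–Davis–Gundy and Minkowski inequalities, applied to (3.1), give the claim with $\sup_{j\le s\le(j+1)\wedge t}f_s(y)^2$ in place of $f_j(y)^2$.

For such $s$ we have $|f_s|\le|f_j|e^{|\mathcal L|}$, with absolute values taken entrywise. The matrix $|\mathcal L|$ is tridiagonal with bounded entries, and the weights $\|Y_j(y)\|_n^2$ change by a bounded factor between neighbours. So $e^{|\mathcal L|}$ is bounded on the weighted $\ell^2$ space, and the supremum can be removed. ∎

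For a function $f$ on $\Lambda$, let

$$[f]=\max_x|f(x)|+\max_{x\ne x'}\frac{|f(x)-f(x')|}{(|x-x'|/N)^{1/4}}.$$

**Proposition 4.5.** Fix $n\ge2$ and $0<\tau<T$. The following hold for every initial height function.

**(i)** If $m_0=1$ and $t\le TN^2$, then

$$U(t):=\sum_x\pi(x)^2\|Y_t(x)\|_n^2\le C(1+t)^{-1/2},\qquad\|\pi(\varphi_k\xi_t)\|_n^2\le C(k+1)^3\lambda^2(1+t)^{1/2}.$$

The case $k=0$ bounds $m_t-1$.

**(ii)** If $m_0=1$ and $\tau N^2\le t\le TN^2$, then

$$\|\xi_t(x)-\xi_t(x')\|_n\le C\lambda|x-x'|^{1/2},\qquad\|[\xi_t]\|_n\le C\varepsilon,\qquad\|[Y_t]\|_n\le C.$$

**(iii)** If instead $Y_0\le1$ everywhere, then $\|\max|\xi_t|\|_n\le C(t/N^2)^{1/8}$ for $1\le t\le TN^2$.

*Proof.* We use the following form of Gronwall's lemma. Let $f(t)$ be $1$ or $(1+t)^{-1/2}$, and suppose that

$$u(t)\le Cf(t)+C\lambda^2\sum_{j<t}(1+t-j)^{-1/2}u(j)\qquad(t\le TN^2). \tag{4.6}$$

Then $u\le C'f$. This follows by iteration, because $\lambda^2\sqrt{1+t}$ is bounded.

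(i) Apply Lemma 4.4 with $v=\delta_x$, multiply by $\pi(x)^2$ and sum over $x$. Using $\pi(x)P_t(x,y)=\pi(y)P_t(y,x)$ and (d), we find that $U$ satisfies (4.6) with $f=(1+t)^{-1/2}$. The second bound is Lemma 4.4 with $v=\varphi_k\pi$, for which $vP_s=e^{-g_ks}v$.

(ii) Let $V(t)=\max_x\|Y_t(x)\|_n^2$. By (c), $(P_tY_0)^2\le C(N^2/t)^3$. In Lemma 4.4 with $v=\delta_x$, the terms $j\le t/2$ contribute at most

$$C(N^2/t)^3\lambda^2\sum_jU(j)\le C\varepsilon^2(N^2/t)^3,$$

again by (c). For the terms $j>t/2$ we use (d). It follows that $(t/N^2)^3V(t)$ satisfies (4.6) with $f=1$. Hence $V\le C$ on $[\tau N^2/2,TN^2]$, and the same splitting gives $\|\xi_t(x)\|_n\le C\varepsilon$.

Now take $v=\delta_x-\delta_{x'}$. For $j\le t/2$, (a) and (c) give $|vP_{t-j}(y)|\le C\pi(y)|x-x'|/N$. These terms contribute at most $C\lambda^2|x-x'|^2/N$. By (e), the others contribute at most $C\lambda^2|x-x'|$. Kolmogorov's criterion now bounds $[\xi_t]$. Finally $[P_tY_0]\le C$, by (a) and (c).

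(iii) Here $V$ itself satisfies (4.6) with $f=1$. By (d) and (e),

$$\|\xi_t(x)\|_n\le C\lambda t^{1/4},\qquad\|\xi_t(x)-\xi_t(x')\|_n\le C\lambda|x-x'|^{1/2}.$$

The geometric mean of these bounds is at most $C(t/N^2)^{1/8}(|x-x'|/N)^{1/4}$. Kolmogorov's criterion concludes the proof. ∎

By the Markov property and homogeneity, these estimates also apply conditionally from any later starting time.

The next proof adapts Mueller's positivity argument for the SHE [M].

**Proposition 4.6.** Fix $0<\tau<T$ and $\theta>0$. There is $c_0>0$ such that $\mathbf P(\min Y_t\ge c_0)\ge1-\theta$ for all large $N$, all initial states with $m_0=1$, and all $t\in[\tau N^2,TN^2]$.

*Proof.* By Proposition 4.5(i), we can choose $\tau_1<\tau/2$ so that $m_{\tau_1N^2}\ge\frac12$ with probability at least $1-\theta/3$. By (ii), there is then $c_1>0$ such that, with probability at least $1-2\theta/3$, we have $Y_{\tau_1N^2}\ge\frac14$ on an interval of length $c_1N$.

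Divide the remaining time into $n$ steps of equal length $R^2$, so that $R\asymp N/\sqrt n$. Take $n$ so large that $3R\le c_1N$ and $n\lfloor R\rfloor\ge N$.

Suppose that at the start of a step $Y\ge u$ on an interval $I$ of length at least $3R$. Since $|\sigma|\le1$, (2.1) provides a height function $h^*$ whose transform lies in $[ue^{-2\lambda},u]$ everywhere. The transform $\tilde Y$ of $h\wedge h^*$ is at most $u$ everywhere and at least $u/2$ on $I$. Under the height coupling it remains below $Y$.

By (f), $P_{R^2}\tilde Y\ge2c_2u$ within distance $R$ of $I$, with $c_2>0$ independent of $n$. By Proposition 4.5(iii) with exponent $16$, the noise during the step exceeds $c_2u$ somewhere with probability at most $Cn^{-2}$. Outside this event, $Y\ge c_2u$ within distance $R$ of $I$ at the end of the step.

After $n$ successful steps, $Y_t\ge c_2^n/4$ on all of $\Lambda$. The total failure probability is at most $2\theta/3+C/n$, which is below $\theta$ for large $n$. ∎

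## 5 Proofs of the main theorems

### 5.1 The key coalescence estimate

**Proposition 5.1.** For all $\tau,L,\theta>0$ there is $\iota>0$ such that the following holds for all large $N$. If

$$\pi\big|\bar Y[\eta]-1\big|\le L\varepsilon\qquad\text{and}\qquad\pi\big|\bar Y[\eta]-\bar Y[\eta']\big|\le\iota\varepsilon,$$

then $\|Q_{\tau N^2}(\eta)-Q_{\tau N^2}(\eta')\|_{\rm TV}\le\theta$.

*Proof.* Choose height functions $h,h'$ for $\eta,\eta'$ and a common constant $c_*$, so that $h$ has mass $1$ and $h'$ has mass in $[e^{-\lambda},e^\lambda]$. Since $\lambda=\varepsilon/\sqrt N$, we have $\pi|Y_0-Y_0'|\le2\iota\varepsilon$ for large $N$.

Let $h^+=h\vee h'$, and let $h^-$ be either $h$ or $h'$. Run $h^\pm$ under the height coupling, and let $t_*$ be the time at which they coincide. By the triangle inequality it suffices to show that $\mathbf P(t_*>\tau N^2)\le\theta/2$.

The process

$$y_t=(m_t^+-m_t^-)/\varepsilon$$

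is a nonnegative martingale with $y_0\le2\iota$, and it vanishes exactly from time $t_*$ on. For small $\iota$ both initial masses lie in $[\frac12,2]$, and $\pi|Y_0^+-1|\le(L+1)\varepsilon$. No constant below depends on $\iota$.

*Counting peaks.* Let $S=\{x:h^+(x)>h^-(x)\}$. The *hill* of a peak $z$ of $h^+$ is the maximal interval on which $h^+$ increases towards $z$. Let $\ell(x)$ be the number of sites in the largest hill containing $x$.

From each $x\in S$, climb along $h^+$ to a peak $z(x)$. During the climb $h^+-h^-$ cannot decrease, so $z(x)\in S$. Nor can $\psi e^{\lambda h^+}$ decrease, since $|\sigma|\le1$. At most $\ell(x)$ sites are sent to the same peak as $x$. Therefore

$$\sum_{z\in S,\ z\text{ a peak of }h^+}\big(\pi(z)Y^+(z)\big)^2\ \ge\ c\sum_{x\in S}\frac{(\pi(x)Y^+(x))^2}{\ell(x)}. \tag{5.1}$$

*A concave function of the martingale.* Let $f(y)=y^{1/4}$. For any jump $J$ the quantity $f(y)+f'(y)J-f(y+J)$ is nonnegative. For $-y\le J<0$ it is at least $\frac3{32}y^{-7/4}J^2$.

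A peak $z\in S$ of $h^+$ drops at rate at least $c$ while $h^-$ stays fixed. This lowers $y$ by at least $c\,\pi(z)Y^+(z)/\sqrt N$. Itô's formula for $f(y_t)$, localization and (5.1) now give

$$\mathbf E\int_0^{t_*}y_t^{-7/4}\,\frac1N\sum_{x\in S_t}\frac{(\pi(x)Y_t^+(x))^2}{\ell_t(x)}\,dt\ \le\ Cy_0^{1/4}. \tag{5.2}$$

*Good times.* Call $t\in[\tau N^2/2,\tau N^2]$ *good* if

$$\min Y_t^+\ge c_0,\qquad\max(Y_t^+-Y_t^-)\le C_0\varepsilon,\qquad\frac1N\sum_x\psi(x)^{-2/3}\ell_t(x)^{4/3}\le C_0 .$$

We claim that $c_0$ and $C_0$ can be chosen so that each such $t$ is good with probability at least $1-\theta/4$. Proposition 4.6 handles the first condition and fixes $c_0$. For the second, (c) gives $P_t(Y_0^+-Y_0^-)\le C\varepsilon$, and Proposition 4.5(ii) bounds $\xi_t^\pm$.

For the third, apply (a) and (c) to $Y_0^+-1$ to get $|\nabla P_tY_0^+|\le C\varepsilon/N$. With Proposition 4.5(ii), this yields

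$$\|Y_t^+(x+l)-Y_t^+(x)\|_6\le C\lambda\sqrt l .$$

If $h_t^+$ is monotone on $[x,x+l]$, this increment has absolute value at least $c\lambda l\min Y_t^+$, because $|\sigma|\le1-c$. So the probability that $h_t^+$ is monotone there and $\min Y_t^+\ge c_0$ is at most $Cl^{-3}$.

If $\ell_t(x)>2l$, then such a monotone stretch lies within distance $2l$ of $x$. Hence

$$\mathbf P\big(\ell_t(x)>2l,\ \min Y_t^+\ge c_0\big)\le Cl^{-2}.$$

It follows that $\mathbf E[\ell_t(x)^{4/3};\ \min Y_t^+\ge c_0]\le C$. Since $\frac1N\sum\psi^{-2/3}\le C$ by (4.1), Markov's inequality proves the claim.

*Conclusion.* At a good time, Hölder's inequality gives

$$y_t\le\frac CN\sum_{S_t}\psi^2\le C\Big(\frac1N\sum_{S_t}\frac{\psi^4}{\ell_t}\Big)^{4/7}\Big(\frac1N\sum_\Lambda\psi^{-2/3}\ell_t^{4/3}\Big)^{3/7}\le C\Big(\frac1N\sum_{S_t}\frac{\psi^4}{\ell_t}\Big)^{4/7}.$$

At such a time we also have $\pi Y_t^+\ge c\psi^2/N$. So the integrand in (5.2) is at least $cN^{-2}$ at good times before $t_*$. The expected Lebesgue measure of these times is therefore at most $CN^2\iota^{1/4}$.

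If $t_*>\tau N^2$, every time in $[\tau N^2/2,\tau N^2]$ is either such a time or is not good. Thus

$$\mathbf P(t_*>\tau N^2)\le C\iota^{1/4}+\theta/4,$$

and it remains to choose $\iota$ small. ∎

Define $\Theta(\eta)=\big(\varepsilon^{-1}\pi(\varphi_k\bar Y[\eta])\big)_{1\le k\le N}$, extended by zeros to an element of $\ell^2$.

**Corollary 5.2.** Let $\eta,\eta'$ be random configurations such that $\Theta(\eta)$ and $\Theta(\eta')$ converge in law in $\ell^2$ to $\mu$ and $\mu'$. Let $D_N(t)$ be the total variation distance at time $t$ between the processes started from the laws of $\eta$ and $\eta'$. Then for every $\tau>0$,

$$\limsup_ND_N(\tau N^2)\ \le\ \|\mu-\mu'\|_{\rm TV}\ \le\ \liminf_ND_N(0).$$

*Proof.* The second inequality is the lower semicontinuity of total variation under weak convergence.

For the first, glue a maximal coupling of $\mu$ and $\mu'$ to Skorokhod couplings for the two convergences. This couples $\eta$ and $\eta'$ so that, for every $\iota>0$,

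$$\mathbf P\big(\|\Theta(\eta)-\Theta(\eta')\|_{\ell^2}>\iota\big)\le\|\mu-\mu'\|_{\rm TV}+o(1).$$

By Parseval's identity,

$$\pi\big|\bar Y[\eta]-\bar Y[\eta']\big|\le\varepsilon\|\Theta(\eta)-\Theta(\eta')\|_{\ell^2},\qquad\pi\big|\bar Y[\eta]-1\big|\le\varepsilon\|\Theta(\eta)\|_{\ell^2}.$$

The last norm is tight, so Proposition 5.1 applies. ∎

### 5.2 The KPZ scale: proof of Theorem 2.8

Since $\varepsilon\ge1/K$, the first hypothesis of Proposition 5.1 always holds with $L=2K$.

*Upper bound.* By Lemma 4.3(i), there is $t_0=T_0N^2$ with $G_{t_0}\ge\frac12$. Let $h^-\le h^+$, and use a common constant $c_*$ with $m_0^+=1$. Then

$$\mathbf E\big[Y_{t_0}^+(x)-Y_{t_0}^-(x)\big]\ge\tfrac12(1-m_0^-).$$

Under the height coupling, $0\le Y^+-Y^-\le Y^+\sqrt{\lambda(h^+-h^-)}$. The Cauchy–Schwarz inequality and Proposition 4.5(ii) give

$$\lambda\,\mathbf E\big[h_{t_0}^+(x)-h_{t_0}^-(x)\big]\ge c\,(1-m_0^-/m_0^+)^2\qquad(x\in\Lambda). \tag{5.3}$$

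This inequality involves only the marginal laws, so it holds under any coupling.

Now run $\eta\le\eta'$ under the basic coupling. Let $\omega_t$ be $2\lambda$ times the number of sites where they disagree. Choose heights with $h(0)=h'(0)$, and put $h''=h+\omega_0/\lambda$. Then $h\le h'\le h''$, and

$$\omega_0-\omega_t=\lambda\big[h_t'(0)-h_t(0)\big]+\lambda\big[h_t''(N)-h_t'(N)\big].$$

The masses of $h$ and $h''$ have ratio $e^{-\omega_0}$. So one of the pairs $(h,h')$ and $(h',h'')$ has mass ratio at most $e^{-\omega_0/2}$. By (5.3),

$$\mathbf E\,\omega_{t_0}\le\omega_0-c\,(1\wedge\omega_0)^2.$$

Apply this repeatedly to the processes started from $\ominus$ and $\oplus$. As $\omega_t$ is nonincreasing,

$$c\,j\ \mathbf E\big[(1\wedge\omega_{N^2+jt_0})^2\,\big|\,\mathcal F_{N^2}\big]\le\omega_{N^2}=\log\frac{Y_{N^2}^\oplus(N)\,Y_{N^2}^\ominus(0)}{Y_{N^2}^\oplus(0)\,Y_{N^2}^\ominus(N)}.$$

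The right side is tight by Propositions 4.5(ii) and 4.6. Hence $\omega_{N^2+jt_0}\to0$ in probability as $N\to\infty$ and then $j\to\infty$.

Any two copies of the process lie between these extremal ones, and so satisfy $\pi|\bar Y[\eta_t]-\bar Y[\eta_t']|\le e^{\omega_t}-1$. Proposition 5.1 now gives a constant $T_1$ such that, for all large $N$,

$$\max_{\eta,\eta'}\|Q_{T_1N^2}(\eta)-Q_{T_1N^2}(\eta')\|_{\rm TV}\le\tfrac12.$$

This quantity is submultiplicative in time and dominates $d_N$. The upper bound follows.

*Lower bound.* We use a cancellation of Karlin–McGregor type. Run $\oplus$ and $\ominus$ under the basic coupling, each with initial mass one, and set

$$\mathcal D_t=\sum_{x,y}\pi(x)\pi(y)\big(\varphi_1(x)-\varphi_1(y)\big)Y_t^\oplus(x)Y_t^\ominus(y)=m_t^\oplus m_t^\ominus\big(F(\eta_t^\oplus)-F(\eta_t^\ominus)\big).$$

The martingales $M^\oplus(x)$ and $M^\ominus(y)$ can jump together only if $x=y$, and there the coefficient vanishes. So (3.1) gives $\mathbf E\mathcal D_t=e^{-g_1t}\mathcal D_0$.

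By Lemma 4.3, $\mathcal D_0\ge c$ and $0\le F(\eta_t^\oplus)-F(\eta_t^\ominus)\le C$. Iterating Proposition 4.5(i) gives $\|m_t\|_4\le Ce^{Ct/N^2}$. By the Cauchy–Schwarz inequality,

$$ce^{-Ct/N^2}\le\mathbf E\big(F(\eta_t^\oplus)-F(\eta_t^\ominus)\big)^2\le C\big(\mathbf EF(\eta_t^\oplus)-\mathbf EF(\eta_t^\ominus)\big)\le C\,d_N(t).$$

*Short times.* The function $\varphi_1$ is bounded and increasing, with mean zero and variance one. So $\varphi_1(N)\ge c$, and

$$\varphi_1(N)-F(\eta)=\pi\big((\varphi_1(N)-\varphi_1)\bar Y[\eta]\big)\ge c\min\bar Y[\eta].$$

Under $Q_\infty$ the variable $1/\min\bar Y$ is tight. To see this, run the stationary process for time $N^2$ and apply Propositions 4.5(i) and 4.6.

On the other hand, $\psi e^{\lambda x}$ grows by a factor of at least $e^{c\lambda}$ per step. Hence $\varphi_1(N)-F(\oplus)\le C/(\lambda N)\to0$. Starting from $\oplus$,

$$F(\eta_t)=\big(e^{-g_1t}F(\oplus)+\pi(\varphi_1\xi_t)\big)/m_t.$$

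By Proposition 4.5(i), $\varphi_1(N)-F(\eta_{TN^2})\to0$ in probability as $N\to\infty$ and then $T\to0$. So $F$ distinguishes the two laws with probability tending to one.

These three bounds give $t_{\rm mix}(\theta)\asymp N^2$ for each $\theta$. They also give $t_{\rm mix}(\theta)\ge cN^2\log(1/\theta)$ for small $\theta$, which excludes cutoff. ∎

### 5.3 Identifying the profile: proof of Theorem 2.9

Let $\mathcal Z_T^N(X)=c_*Z_{TN^2}(NX)$, linearly interpolated. We use the following case of the convergence theorem of [CS], extended to all real $A,B$ in [P1, Theorem 1.1].

> Take the parameters of Theorem 2.9. Suppose that the functions $\mathcal Z_0^N$ are bounded in each Hölder norm of exponent less than $\frac12$ and converge uniformly to a positive function $f$. Then $\mathcal Z_T^N\Rightarrow\mathscr Z_T^f$ in $C([0,1])$ for every $T$.

*Arbitrary initial data.* Normalize $m_0=1$, and let $\zeta_N=\frac1N\sum_x\mathcal Z_0^N(x/N)\,\delta_{x/N}$. Since $\psi$ converges to $\Psi_0>0$, the total masses of the $\zeta_N$ are bounded above and below. We claim that

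$$\zeta_N\to\zeta\text{ weakly}\quad\Longrightarrow\quad\mathcal Z_T^N\Rightarrow\mathscr Z_T^\zeta\text{ in }C([0,1])\text{ for every }T>0. \tag{5.4}$$

By Propositions 4.5(ii) and 4.6, for each $\tau>0$ the functions $\mathcal Z_\tau^N$ are tight in all the above Hölder spaces, and their limit points are positive. Apply the quoted theorem from time $\tau$, using Skorokhod's representation. Any limit point of $\mathcal Z_T^N$ then has the law of $\mathscr Z_{T-\tau}^{f_\tau}$, where $f_\tau$ is a limit point of $\mathcal Z_\tau^N$ independent of the noise.

By Proposition 4.5(i) and Lemma 4.3(iii),

$$\mathbf E\Big(\int\Psi_kf_\tau-e^{-e_k\tau}\int\Psi_k\,d\zeta\Big)^2\le C_k\sqrt\tau .$$

The span of the $\Psi_k$ is dense in $C([0,1])$, and $k=0$ controls the total mass. So $f_\tau\to\zeta$ weakly in probability as $\tau\to0$. By the Itô isometry, the same holds for $\mathscr Z_\tau^\zeta$.

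It remains to use continuity in the initial data. If $\zeta^{(n)}\to\zeta$ weakly, then $u_n(T)=\mathbf E\|\mathscr Z_T^{\zeta^{(n)}}-\mathscr Z_T^\zeta\|_{L^2}^2$ satisfies

$$u_n(T)\le\|\mathscr P_T(\zeta^{(n)}-\zeta)\|_{L^2}^2+C\int_0^T(T-S)^{-1/2}u_n(S)\,dS.$$

The first term is at most $CT^{-1/2}$, and it tends to zero locally uniformly in $T>0$. By iteration and dominated convergence, so does $u_n$. Hence the solutions started from $f_\tau$ and from $\mathscr Z_\tau^\zeta$, each run for time $T-\tau$, have the same limit in law as $\tau\to0$. The second has the law of $\mathscr Z_T^\zeta$, which proves (5.4).

By Lemma 4.3(iii) and Parseval's identity, uniform convergence of $\mathcal Z^N_T$ to a positive function $f$ implies that $\Theta$ converges in $\ell^2$ to $\big(\int\Psi_kf\big/\int\Psi_0f\big)_{k\ge1}$. This sequence determines the shape of $f$ and is determined by it. We may therefore apply Corollary 5.2 to laws of shapes.

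*Lower bound.* By (2.1), every smooth positive density is, up to a constant factor, a limit of measures $\zeta_N$. By approximation, so is every $\zeta$.

The stationary shapes are tight by Propositions 4.5 and 4.6. If $\mathsf Q$ is a limit point of their laws, then (5.4), Corollary 5.2 and Theorem 2.8 give $\|\mathsf Q_T(\zeta)-\mathsf Q\|_{\rm TV}\le Ce^{-cT}$ for all $\zeta$. So $\mathsf Q=\mathsf Q_\infty$, and the whole sequence converges. Corollary 5.2 then yields

$$\liminf_Nd_N(TN^2)\ge\mathsf d(T).$$

*Upper bound.* Every sequence of initial states has a subsequence along which $\zeta_N$ converges. So (5.4) and Corollary 5.2 give

$$\limsup_Nd_N((T+u)N^2)\le\mathsf d(T)\qquad(u>0). \tag{5.5}$$

To remove $u$, let $s=TN^2/2$. By Proposition 4.2(b),

$$\max|P_{uN^2}Y_s-Y_s|\le Cu^{1/8}[Y_s].$$

By Proposition 4.5(iii), the conditional $L^2$ norm of $\max|Y_{s+uN^2}-P_{uN^2}Y_s|$ obeys the same bound. Both $[Y_s]$ and $1/m_s$ are tight. Therefore $\pi|\bar Y[\eta_{s+uN^2}]-\bar Y[\eta_s]|\to0$ in probability as $N\to\infty$ and then $u\to0$, uniformly in the initial state.

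Proposition 5.1 with $\tau=T/2$ now gives

$$\lim_{u\to0}\limsup_N\max_\eta\|Q_{(T+u)N^2}(\eta)-Q_{TN^2}(\eta)\|_{\rm TV}=0.$$

Together with (5.5), this completes the proof. ∎

### 5.4 Below the KPZ scale: proof of Theorem 2.10

Suppose that $\varepsilon\to0$, and put

$$a_N=\max_\eta|F(\eta)|,\qquad s_N=g_1^{-1}\log(a_N/\varepsilon).$$

By Lemma 4.3(ii), $a_N/\varepsilon\asymp\min(\sqrt N,1/\varepsilon)$. In particular $s_N/N^2\to\infty$ and $s_N\le CN^2\log(1/\varepsilon)$.

We first work along a subsequence on which $A_N$ and $B_N$ converge in $(-\infty,\infty]$, and the monotone functions $\sigma(\lfloor NX\rfloor)$ converge almost everywhere to some $\sigma_\infty$. Put $\bar g_k=e_k-e_0$ and

$$\Sigma_{kl}=\frac1{\bar g_k+\bar g_l}\int_0^1\Psi_0^2\,\Psi_k\Psi_l\,(1-\sigma_\infty^2)\,dX\qquad(k,l\ge1).$$

Let $\mathcal N_v$ be the Gaussian law on $\ell^2$ with covariance $\Sigma$ and mean $(v,0,0,\dots)$.

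**Lemma 5.3.** Let $s_N-O(N^2)\le t\le2s_N$, and take deterministic initial states with $\varepsilon^{-1}e^{-g_1t}F(\eta_0)\to v$. Then $\Theta(\eta_t)\Rightarrow\mathcal N_v$ in $\ell^2$.

*Proof.* *Long time bounds.* For $N^2\le s\le2s_N$, divide $[0,s]$ at times $u_i$ into $O(\log\frac1\varepsilon)$ blocks of length between $N^2$ and $2N^2$. Then

$$\xi_s=\sum_iP_{s-u_i}\big(Y_{u_i}-P_{u_i-u_{i-1}}Y_{u_{i-1}}\big).$$

By Proposition 4.5, $\|m_{u_i}\|_n\le(1+C\varepsilon)\|m_{u_{i-1}}\|_n$, and the $i$th term has norm at most $C\varepsilon\|m_{u_{i-1}}\|_n$ at each site. So $\|\xi_s(x)\|_n\le C\varepsilon\log\frac1\varepsilon\to0$.

It follows that $\|Y_s(x)\|_n\le C$ on this range. Moreover $Y_s(x)\to1$ in $L^n$, uniformly in $x$ and $s\in[s_N/2,2s_N]$. In particular $m_t\to1$.

*Tightness.* With $I_k=\varepsilon^{-1}\pi(\varphi_k\xi_t)$ we have

$$m_t\,\Theta_k(\eta_t)=\varepsilon^{-1}e^{-g_kt}\pi(\varphi_kY_0)+I_k .$$

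For $k=1$ the first term tends to $v$. For $k\ge2$ it is at most $Ck^{3/2}e^{-(g_k-g_1)t}$ in absolute value. These terms tend to zero in $\ell^2$, by Lemma 4.3 and $e_2>e_1$.

Lemma 4.4 gives

$$\mathbf EI_k^2\le\frac CN\sum_{j<t}e^{-2g_k(t-j)}\sum_y\pi(y)^2\varphi_k(y)^2\,\|Y_j(y)\|_2^2\le\frac C{k^2}. \tag{5.6}$$

Here the inner sum is at most $C/N$ for $j\ge N^2$, and at most $Ck^3(1+j)^{-1/2}$ for $j<N^2$. This proves tightness in $\ell^2$. The same bounds show that, for each fixed $S$,

$$\mathbf E\,\pi\big((Y_s-m_s)^2\big)\le C\varepsilon^2\qquad(t-SN^2\le s\le t). \tag{5.7}$$

*Local equilibrium.* Fix a macroscopic interval $I$ away from the boundary, and a time interval of length proportional to $N^2$ inside $[t-SN^2,t]$. Let

$$R_r=\frac1N\sum_{x\in I}\eta(x)\eta(x+r),$$

and write $\bar R_r$ for its average over the time interval. We claim that $\bar R_1-\frac1N\sum_{I}\sigma^2\to0$ in probability.

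Up to errors $O_r(\lambda+1/N)$, the drift of $R_1$ is $R_2-R_1$, and for $r\ge2$ the drift of $R_r$ is $R_{r+1}-2R_r+R_{r-1}$. Each $R_r$ is bounded, and its martingale part has variance $O(N)$ over the time interval. So the time averages of these drifts tend to zero. By induction, $\bar R_r-\bar R_1\to0$ in probability for each fixed $r$.

Let $\eta^l(x)=\frac1l\sum_{i=1}^l\eta(x+i)$. Expanding the square shows that the time average of $\frac1N\sum_I\eta^l(x)^2$ is $\bar R_1+O(1/l)+o(1)$. On the other hand,

$$\eta_s^l(x)=\frac1l\sum_{i=0}^{l-1}\sigma(x+i)+\frac1{\lambda l}\log\frac{Y_s(x+l)}{Y_s(x)}. \tag{5.8}$$

Restart the process at time $s-N^2$. By (5.7), Proposition 4.2(a),(c) and Proposition 4.5(ii),

$$\|Y_s(x+l)-Y_s(x)\|_2\le C\varepsilon l/N+C\lambda\sqrt l\le C\lambda\sqrt l .$$

The last term of (5.8) is bounded by $2$, and $Y_s\to1$. So its $L^2$ norm is at most $Cl^{-1/2}+o(1)$. Since $\sigma$ is bounded and monotone, its block averages may be replaced by $\sigma(x)$ in the sum over $I$. Letting $N\to\infty$ and then $l\to\infty$ proves the claim.

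*The limit.* By (3.1), $I_k$ is the terminal value of a martingale. As in (5.6), the part accumulated before time $t-SN^2$ has variance at most $Ce^{-cS}+o(1)$. By (3.2), the predictable covariation of the remaining parts of $I_k$ and $I_l$ is

$$\frac1{N^3}\int_{t-SN^2}^te^{-(g_k+g_l)(t-s)}\sum_{0<x<N}(\psi^2\psi_k\psi_l)(x)\big(1-\eta_s(x)\eta_s(x+1)\big)Y_s(x)^2\,ds+o(1).$$

Replace $Y_s$ by $1$, approximate the deterministic factors by step functions, and use local equilibrium. The expression converges in probability to $(1-e^{-(\bar g_k+\bar g_l)S})\Sigma_{kl}$.

The jumps are $O(N^{-3/2}Y_s(x))$, so the expected sum of their fourth powers is $O(N^{-3})$. The martingale central limit theorem, followed by $S\to\infty$, proves the lemma. ∎

*Proof of Theorem 2.10.* Take $t=2s_N$ in Lemma 5.3. Then $v=0$ for every sequence of initial states, so $\Theta\Rightarrow\mathcal N_0$ under $Q_\infty$.

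By the Cameron–Martin theorem,

$$\|\mathcal N_v-\mathcal N_0\|_{\rm TV}=\operatorname{erf}\big(\chi|v|/\sqrt8\big),\qquad\chi^2=\sup_u\frac{u_1^2}{\sum_{k,l}u_k\Sigma_{kl}u_l},$$

where $u$ ranges over nonzero finitely supported sequences. Clearly $\chi>0$.

To see that $\chi<\infty$, let $f_T=\sum_ku_ke^{-\bar g_kT}\Psi_k$. Since $1-\sigma_\infty^2\ge c$ and $|\Psi_1|\le C\Psi_0$,

$$\sum_{k,l}u_k\Sigma_{kl}u_l=\int_0^\infty\!\!\int_0^1(1-\sigma_\infty^2)\Psi_0^2f_T^2\,dX\,dT\ \ge\ c\int_0^\infty\Big(\int_0^1\Psi_1f_T\,dX\Big)^2dT=\frac{c\,u_1^2}{2\bar g_1}.$$

Now fix $s\in\mathbb R$ and let $t=s_N+s/g_1$. Initial states with $|F|=a_N$ have $|v|=e^{-s}$. Lemma 5.3 and Corollary 5.2 therefore give

$$\liminf_Nd_N(t)\ge\operatorname{erf}(\chi e^{-s}/\sqrt8).$$

For arbitrary initial states, apply the same two results at time $t-\tau N^2$, where every limit point $v$ satisfies $|v|\le e^{-s+\bar g_1\tau}$. Letting $\tau\to0$ gives the matching upper bound. Thus, along our subsequence,

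$$d_N(s_N+s/g_1)\to\operatorname{erf}(\chi e^{-s}/\sqrt8)\qquad(s\in\mathbb R).$$

Finally, choose $t_N$ with $d_N(t_N)=\operatorname{erf}(1)$. Since $d_N$ is monotone, along the subsequence we have $g_1(t_N-s_N)\to\log(\chi/\sqrt8)$ and $d_N(t_N+s/g_1)\to\operatorname{erf}(e^{-s})$. Every subsequence has a further subsequence of the kind considered. Hence $t_N=s_N+O(N^2)$, and the convergence holds along the full sequence. ∎
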